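\documentclass[10pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pfis}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\fd}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathsf{H}}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\cR}{\mathsf{R}}
\newcommand{\cT}{\mathsf{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
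\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\title{The cohomological invariants of spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

Let $K$ be a field of characteristic not $2$, and write $h^*(L)=H^*(L,\mathbb{Z}/2)$ for any extension $L/K$. Following Serre \cite{GMS}, a mod $2$ cohomological invariant of a functor $F:\mathbf{Field}_{/K}\to\mathbf{Set}$ is a natural transformation $F\to h^*$. These invariants form an $h^*(K)$-module $IC(F)$, and the invariants of an algebraic group are those of its functor of torsors. Throughout the article \emph{we assume that $-1$ is a square in $K$}.

Serre determined the invariants of $O_n$ and $SO_n$. The next case is the split group $\Spin_n$, together with the functor $F_n$ of $n$-dimensional quadratic forms with trivial discriminant and Clifford invariant (for even $n$, the $n$-dimensional forms in $I^3$). Building on work of Rost, Garibaldi \cite{Gar} found the invariants of $\Spin_n$ for $n\le 12$, and Rigby \cite{Rig} those of $\Spin_{14}$, under the same assumption on $-1$. These results rest on explicit parametrizations of the forms in $F_n$. From $n=15$ on the essential dimension grows exponentially \cite{BRV}, Merkurjev has conjectured that no rational parametrization exists (see \cite{Mer,RS}), and to our knowledge the invariants have not been determined in a single case. Garrel, who raises this problem in \cite{G2}, described the invariants of the functor $I^3$ of Witt classes, where no bound is put on the dimension. In \cite{G1} he developed a formalism for invariants of similarity classes, called \emph{even} invariants, and studied invariants through the combinatorics of the Pfister forms attached to a diagonalization. We take that point of view as our starting point.

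Our main result (Theorems \ref{thm_odd}, \ref{thm_even} and \ref{thm_spin}) is the determination of all mod $2$ invariants of $F_n$ and of $\Spin_n$, for every $n\ge 3$. Put
\[ m=\left\lfloor \frac{n-1}{2}\right\rfloor,\qquad
   \ell(m)=\left\lfloor \frac m4\right\rfloor+\left\lfloor \frac{m+1}{4}\right\rfloor . \]
Then $IC(\Spin_n)$ is a free $h^*(K)$-module, with the following explicit basis.
\begin{itemize}
\item If $n$ is odd, there is an invariant of degree $\min(3d,m)$ for each $0\le d\le \ell(m)$. There is one more, of degree $m+1$, if $n\equiv\pm1 \bmod 8$.
\item If $n$ is even, there is an invariant of degree $\min(3d,m)$ for each $0\le d\le \ell(m)$ such that $d$ is odd or $3d\le m+1$, and it comes with a second one of degree $m+1$ when $3d\ge m$. There is one more, of degree $m$, if $n\equiv 10 \bmod 12$, and there are two more, of degrees $m+1$ and $m+2$, if $n\equiv 0\bmod 8$.
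\end{itemize}
This agrees with \cite{Gar,Rig} for small $n$. In the first new cases the degrees are:
\[
\begin{array}{c|l@{\qquad}c|l}
15 & 0,3,6,7,8     & 20 & 0,3,6,9,10\\
16 & 0,3,6,7,8,8,9 & 21 & 0,3,6,9,10\\
17 & 0,3,6,8,8,9   & 22 & 0,3,6,9,10\\
18 & 0,3,6,8,9     & 23 & 0,3,6,9,11,11,12\\
19 & 0,3,6,9,9     & 24 & 0,3,6,9,11,11,12,12,12,13
\end{array}
\]
The basis elements of degree less than $m$ are Garrel's divided powers of the Arason invariant. There are about $n/12$ others, and we obtain them as sums, over the sign changes of a diagonalization, of Pfister forms provided by a theorem of Becher \cite{Bec}.

In Section \ref{sec_coef} we attach to an invariant a family of coefficients, indexed by self-orthogonal binary codes. Such codes have been used before to bound the essential dimension of spin groups \cite{ChS}.

In Section \ref{sec_chain} we show that the coefficients determine the invariant. As a substitute for a parametrization we prove a chain lemma for split tensor products of quaternion algebras, valid after an extension of odd degree (for a small number of factors, see \cite{Siv,Bae}). The parity of the degree is computed on a compact real form, with the method of Bott--Samelson and Demazure \cite{BS,Dem}, applied to the extraspecial groups studied by Quillen \cite{Qui}.

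Section \ref{sec_codes} bounds the number of independent coefficients, by a graphical calculus modelled on Gordan's algorithm for binary forms. The relations which appear there are, in top degree, those defining the universal embedding of the binary symplectic dual polar space \cite{Li,BB}, but we do not use the results of those papers. In Section \ref{sec_constr} we construct enough invariants to meet the bound, and Section \ref{sec_class} contains the classification.

\section{Coefficients of an invariant}\label{sec_coef}

\subsection{Square classes and norms}

We write $G(L)=L^\times/(L^\times)^2$ and $(a,b)=(a)\cup(b)$. Since $-1$ is a square, $(a,a)=0$. By \cite[\S16]{GMS}, every invariant of $G^r$ can be written uniquely as
\begin{equation}\label{eq_serre}
 (t_1,\dots,t_r)\longmapsto \sum_{I\subset\{1,\dots,r\}}\lambda_I\prod_{i\in I}(t_i),\qquad \lambda_I\in h^*(K).
\end{equation}
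As this holds over every base field, an invariant of $F\times G$ is uniquely of the form $\alpha_0(x)+(t)\alpha_1(x)$ with $\alpha_0,\alpha_1\in IC(F)$.

\begin{lem}\label{lem_norm}
Let $a\in G(L)$, and let $\beta$ be an invariant over $L$ of the functor $L'\mapsto\{c\in G(L') : (a,c)=0\}$. If $\beta(c)=\beta(1)$ over all fields in which $a$ is a square, then $\beta$ is constant.
\end{lem}

\begin{proof}
We may assume $\beta(1)=0$. To prove that $\beta(c)=0$ over $L'$, we may also assume that $L'$ is perfect and that $a$ and $c$ are not squares in $L'$. Then $c$ is the class of $t_0^2-a$ for some $t_0\in L'$.

Consider $\theta=\beta(t^2-a)\in h^*(L'(t))$, and the completion $L'(P)((\varpi))$ at a closed point $P$ of the affine line. If $P$ is the zero of $t^2-a$, then $a$ is a square in the completion, so $\theta$ vanishes there. Otherwise the square class of $t^2-a$ comes from $L'(P)$, so $\theta$ is unramified at $P$, with value $\beta(t(P)^2-a)$. Hence $\theta$ is constant \cite[\S9]{GMS}, the constant is $0$, and so is the value $\beta(c)$ at $t_0$.
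\end{proof}

\begin{coro}\label{cor_pair}
Every invariant of the functor $\{(a,b)\in G^2 : (a)\cup(b)=0\}$ has the form $\lambda_0+\lambda_1(a)+\lambda_2(b)$.
\end{coro}

\begin{proof}
After subtracting such an expression, we may assume that the invariant vanishes when $a=1$ and when $b=1$. Now fix $a$ and apply Lemma \ref{lem_norm}.
\end{proof}

\subsection{Diagonal forms without coordinates}

Let $V$ be a finite-dimensional $\F$-vector space with an alternating form $\fd{\ ,\ }$, possibly degenerate. For $x=\sum v_i\otimes t_i\in V\otimes G(L)$ and $v\in V$ we set
\[ \omega(x)=\sum_{i<j}\fd{v_i,v_j}\,(t_i,t_j)\in h^2(L),\qquad
   \fd{v,x}=\prod_i t_i^{\fd{v,v_i}}\in G(L). \]
Both are well defined, and $\omega(x+v\otimes c)=\omega(x)+(\fd{v,x},c)$.

\begin{defi}
We put $D_V(L)=\{x\in V\otimes G(L) : \omega(x)=0\}$. Two elements of $D_V(L)$ are linked if they are joined by a finite sequence in $D_V(L)$ whose successive differences are pure tensors $v\otimes c$.
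\end{defi}

If $v\ne0$, then $D_{v^\perp}$ is the subfunctor of $D_V$ defined by $\fd{v,x}=1$. Writing $v^\perp=V'\oplus\F v$, we have
\begin{equation}\label{eq_degen}
 D_{V'}\times G\simeq D_{v^\perp},\qquad (x',c)\mapsto x'+v\otimes c .
\end{equation}

\begin{ex}
For a finite set $X$, let $E_X$ be the space of subsets of $X$ of even cardinality, with $\fd{c,c'}=|c\cap c'| \bmod 2$. For $X=\{1,\dots,n\}$ we write $E_n$ and $D_n=D_{E_n}$. An element of $E_n\otimes G(L)$ is a family $(x_1,\dots,x_n)$ of square classes with product $1$, and $\omega(x)=\sum_{i<j}(x_i,x_j)$. Thus $x\mapsto q_x=\fd{x_1,\dots,x_n}$ is a surjection $D_n\to F_n$, and $IC(F_n)\subset IC(D_n)$.

We call the two-element subsets of $X$ \emph{pairs}, and the totally isotropic subspaces of $E_X$ \emph{codes} on $X$, of length $|X|$.
\end{ex}

\subsection{The coefficients}

\begin{defi}
Let $U(V)$ be the $\F$-vector space generated by symbols $[C]$, for all totally isotropic subspaces $C\subset V$, subject to the following relations. For pairwise orthogonal vectors, let $[c_1,\dots,c_r]$ denote the symbol of their span if they are independent, and $0$ otherwise. Then we require
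\begin{equation}\label{eq_add}
 [c_1,\dots,c_{r-1},z+z']=[c_1,\dots,c_{r-1},z]+[c_1,\dots,c_{r-1},z']
\end{equation}
whenever $z$ and $z'$ are orthogonal to the $c_i$ (but not necessarily to each other). The space $U(V)$ is graded by the dimension of $C$.
\end{defi}

If $c_1,\dots,c_r$ are pairwise orthogonal, then $\sum c_i\otimes t_i\in D_V(L)$ for all $t_i$. Given $\alpha\in IC(D_V)$, let $\alpha[c_1,\dots,c_r]\in h^*(K)$ be the coefficient of $(t_1)\cdots(t_r)$ in the expansion \eqref{eq_serre} of $\alpha(\sum c_i\otimes t_i)$. The other terms of this expansion are then $\lambda_I=\alpha[(c_i)_{i\in I}]$.

\begin{prop}
These coefficients define a linear map $U(V)\to h^*(K)$.
\end{prop}

\begin{proof}
Since $(t,t)=0$, the top coefficient is unchanged by the action of $GL_r(\F)$ on $(c_1,\dots,c_r)$. It vanishes if some $c_i$ is zero, hence whenever the $c_i$ are dependent. To prove \eqref{eq_add}, let $\beta(a,b)$ be the coefficient of $(t_1)\cdots(t_{r-1})$ in
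\[ \alpha\Big(\sum_{i<r}c_i\otimes t_i+z\otimes a+z'\otimes b\Big), \]
which is defined when $(a,b)=0$. By Corollary \ref{cor_pair}, $\beta(a,b)=\lambda_0+\lambda_1(a)+\lambda_2(b)$. Evaluating at $(t,t)$, $(t,1)$ and $(1,t)$, we see that the three terms of \eqref{eq_add} are sent to $\lambda_1+\lambda_2$, $\lambda_1$ and $\lambda_2$.
\end{proof}

\section{A chain lemma}\label{sec_chain}

\subsection{Divided differences for an extraspecial group}

In this subsection and the next one, $m\ge3$, $N=2^m$ and $k=N/2$. Let $\Gamma\subset O_N(\Q)$ be the group generated by the matrices $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ acting on each factor of $(\Q^2)^{\otimes m}$. The quotient $V=\Gamma/\{\pm1\}$ is an $\F$-vector space of dimension $2m$. If $g_v$ is a lift of $v\in V$, then
\[ g_v^2=(-1)^{\kappa(v)},\qquad g_vg_w=(-1)^{\fd{v,w}}g_wg_v, \]
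where $\kappa$ is a hyperbolic quadratic form on $V$, with polar form $\fd{\ ,\ }$.

When $\kappa(v)=1$, let $T_v$ be the torus $\{a+bg_v : a^2+b^2=1\}$ over $\Q$. It is normalized by $\Gamma$, and $T_v\cap\Gamma$ is generated by $g_v$. We put $\Gamma_v=T_v\Gamma$, so that $\Gamma_v/T_v=V/\F v$.

We use singular cohomology with coefficients in $\F$. The map $p:B\Gamma\to B\Gamma_v(\R)$ is a circle bundle, and we define an operator of degree $-1$ on $H^*(B\Gamma)$ by $\partial_v=p^*p_*$. Any $\chi\in V^*$ with $\chi(v)=1$ gives a class in $H^1(B\Gamma)$ which is nonzero on the fibre. By the Leray--Hirsch theorem every class can be written $f=p^*f_0+\chi\, p^*f_1$, and then $\partial_vf=p^*f_1$.

The element $n_v=(1+g_v)/\sqrt2$ of $T_v(\R)$ normalizes $\Gamma$, and induces on $V$ the reflection $w\mapsto w+\fd{v,w}v$. It acts trivially on the image of $p^*$, so
\begin{equation}\label{eq_divided}
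 f+n_v^*f=(\chi+n_v^*\chi)\,\partial_vf .
\end{equation}

Let $\Lambda\subset V$ be an $m$-dimensional subspace on which $\kappa$ vanishes. Its preimage $\widehat\Lambda\subset\Gamma$ is elementary abelian. We have $H^*(B\widehat\Lambda)=\F[z,\chi_1,\dots,\chi_m]$, where the $\chi_i$ are a basis of $\Lambda^*$, and the weights of $\widehat\Lambda$ on $\R^N$ are the $z+\chi$ for $\chi\in\Lambda^*$. We say that $f\in H^*(B\Gamma)$ is \emph{visible} if its restriction to some $\widehat\Lambda$ is nonzero.

\begin{lem}\label{lem_visible}
Let $f$ be visible and homogeneous. If $0<\deg f<k$, or if $f$ restricts to zero on some $\widehat\Lambda$, then $\partial_vf$ is visible for some $v$.
\end{lem}

\begin{proof}
Suppose not. By \eqref{eq_divided}, the family of restrictions of $f$ is invariant under the group $\mathcal N$ generated by $\Gamma$ and the $n_v$. As $m\ge3$, reflections generate $O(V,\kappa)$ \cite[Chapter 11]{Tay}. By Witt's theorem $\mathcal N$ is therefore transitive on the $\widehat\Lambda$, so all restrictions of $f$ are nonzero. This settles the second case.

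The stabilizer of $\widehat\Lambda$ in $\mathcal N$ surjects onto $GL(\Lambda)$, and $\Gamma$ induces all the substitutions $z\mapsto z+\chi$. So $f|_{\widehat\Lambda}$ is invariant under these, and also under the $k$ substitutions $\chi_i\mapsto\chi_i+\chi$ with $\chi$ in the span of the other $\chi_j$. A polynomial of degree less than $k$ in one variable which is invariant under $k$ translations does not involve that variable. Hence $f|_{\widehat\Lambda}=0$ if $0<\deg f<k$, a contradiction.
\end{proof}

Fix $u\neq0$ with $\kappa(u)=0$, and let $\Phi\subset\PP^{N-1}$ be the fixed locus of $g_u$. It is the disjoint union of two copies of $\PP^{k-1}$, which $\Gamma$ permutes through the character $\fd{u,\cdot}$. Let $\zeta$ be the equivariant first Stiefel--Whitney class of the tautological line bundle on $\PP^{N-1}(\R)$, and put
\[ \tau=\int_{\Phi(\R)}\zeta^{N-1}\in H^{k}(B\Gamma). \]

\begin{prop}\label{prop_word}
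There are $v_1,\dots,v_k\in V$ with $\kappa(v_j)=1$ and $\partial_{v_1}\cdots\partial_{v_k}\tau=1$.
\end{prop}

\begin{proof}
If $u\notin\Lambda$, then $\widehat\Lambda$ exchanges the two components of $\Phi$. So $\tau|_{\widehat\Lambda}$ is a transfer from a proper subgroup of an elementary abelian group, and it is zero.

Let $u\in\Lambda$. On the projective space of a representation with distinct weights $\lambda_i$, the integral of $\zeta^j$ is $\sum_i\lambda_i^j/\prod_{i'\ne i}(\lambda_i+\lambda_{i'})$. On $\PP^{N-1}(\R)$ the integral of $\zeta^{N-1}$ is $1$, which gives $\sum_\chi(z+\chi)^{N-1}=\prod_{\chi\ne0}\chi$. Applying the formula to the two components of $\Phi$, we get
\[ \tau|_{\widehat\Lambda}=\frac{\sum_\chi(z+\chi)^{N-1}}{\prod_{\chi\ne0,\ \chi(u)=0}\chi}
   =\prod_{\chi(u)=1}\chi\neq0 . \]
We may thus apply Lemma \ref{lem_visible} $k$ times, and we reach a visible class of degree $0$.
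\end{proof}

\subsection{A morphism of odd degree}

Fix $v_1,\dots,v_k$ as in Proposition \ref{prop_word}, and let $Y=GL_N/\Gamma$. For a field $L$ of characteristic $0$ and $y\in Y(L)$, let $Z_y$ be the variety of sequences $y=y_0,y_1,\dots,y_k$ in $Y$ such that $y_{j-1}$ and $y_j$ have the same image in $GL_N/\Gamma_{v_j}$. Since $\Phi$ is stable under $\Gamma$, we can define
\[ I_y=\{((y_j),s)\in Z_y\times\PP^{N-1} : s\in y_k\Phi\}. \]
The variety $Z_y$ is smooth of dimension $k$, so $I_y$ is smooth of pure dimension $N-1$.

\begin{prop}\label{prop_degree}
Over a dense open subset of $\PP^{N-1}$, the projection $I_y\to\PP^{N-1}$ is finite \'etale of odd degree. In particular $I_y$ has a closed point of odd degree.
\end{prop}

\begin{proof}
Only the parity needs proof. Over an algebraic closure, a translation by an element of $GL_N$ takes $y$ to the base point. So the degree does not depend on $y$ or $L$, and we may take $y=1$ and $L=\R$.

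For $g\in O_N(\R)$, the fibre of $Y\to GL_N/\Gamma_v$ through $g\Gamma$ is $T_v/\fd{g_v}$, and all its real points come from the circle $T_v(\R)$. By induction on $j$, every real point of $Z_1$ has all its terms $y_j$ in $O_N(\R)/\Gamma$. Thus $Z_1(\R)$ is a compact manifold, and each $y_j$ gives a map from it to $B\Gamma$. It is a tower of circle bundles, the $j$-th of which is the pullback of $B\Gamma\to B\Gamma_{v_j}(\R)$ by $y_{j-1}$. Integration along this bundle sends $y_j^*f$ to $y_{j-1}^*\partial_{v_j}f$.

Now $I_1(\R)$ is the bundle over $Z_1(\R)$ with fibre $\Phi(\R)$ associated with $y_k$. So it is compact too, and the mod $2$ degree of $I_1(\R)\to\PP^{N-1}(\R)$ is
\[ \int_{I_1(\R)}\zeta^{N-1}=\int_{Z_1(\R)}y_k^*\tau=\partial_{v_1}\cdots\partial_{v_k}\tau=1 . \]
The fibre over a general real point therefore has an odd number of real points, and its other points come in conjugate pairs.
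\end{proof}

\begin{thm}\label{thm_chain}
Let $V$ be any alternating space over $\F$, let $L$ be any field of characteristic not $2$ containing $\sqrt{-1}$, and let $x\in D_V(L)$. Then $x$ is linked to $0$ over some extension of $L$ of odd degree.
\end{thm}

\begin{proof}
Assume first that $L$ has characteristic $0$. We use induction on $\dim V$. By \eqref{eq_degen} it is enough to link $x$, over an extension of odd degree, to an element of $D_{u^\perp}$ for some $u\ne0$. There is nothing to do if $V$ is degenerate, so let $(e_i,f_i)_{i\le m}$ be a symplectic basis, and write $x=\sum (e_i\otimes a_i+f_i\otimes b_i)$.

If $m=1$, then $x$ is linked to $e_1\otimes a_1$. If $m=2$, the common slot lemma \cite[III.4.13]{Lam} gives $c$ with $(a_i,b_i)=(a_i,c)$ for $i=1,2$. We replace $b_1$ and then $b_2$ by $c$, and take $u=e_1+e_2$.

If $m\ge3$, we identify $V$ with $\Gamma/\{\pm1\}$ and consider
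\[ Y(L)\longrightarrow H^1(L,\Gamma)\longrightarrow H^1(L,V)=V\otimes G(L). \]
The first map is onto by Hilbert's Theorem 90. The class of the extension $\Gamma$ in $H^2(V,\F)$ is $\kappa$, so the connecting map $V\otimes G(L)\to h^2(L)$ is $\omega$. Hence the image of the composite is $D_V(L)$, and $x$ comes from some $y\in Y(L)$.

By Proposition \ref{prop_degree}, $I_y$ has a point $((y_j),s)$ over an extension $L'$ of odd degree. Let $x_j\in D_V(L')$ be the image of $y_j$. The torsors given by $y_{j-1}$ and $y_j$ induce the same $\Gamma_{v_j}$-torsor, hence the same torsor under $V/\F v_j$. So $x_j-x_{j-1}$ lies in $v_j\otimes G(L')$. Finally, the Galois action on the two components of $y_k\Phi$ is given by the square class $\fd{u,x_k}$. Since $s$ is a rational point of $y_k\Phi$, this class is trivial, as required.

If $L$ has positive characteristic, it is the residue field of a complete discretely valued field of characteristic $0$, which contains $\sqrt{-1}$. Lift the entries of $x$ to units. The lift lies in $D_V$ by Hensel's lemma, so it is linked to $0$ over an extension $M$ of odd degree. The residue field $L'$ of $M$ has odd degree over $L$. A uniformizer defines a specialization $G(M)\to G(L')$ which is compatible with cup products, and we apply it to the chain.
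\end{proof}

\subsection{Detection of invariants}

\begin{thm}\label{thm_detect}
The map $IC(D_V)\to\Hom(U(V),h^*(K))$ is injective.
\end{thm}

\begin{proof}
Suppose that all coefficients of $\alpha$ vanish. In particular $\alpha(0)=0$. We use induction on $\dim V$. For $v\ne0$, with the notation of \eqref{eq_degen}, write
\begin{equation}\label{eq_alpha01}
 \alpha(x'+v\otimes c)=\alpha_0(x')+(c)\,\alpha_1(x').
\end{equation}
Then $\alpha_0[C]=\alpha[C]$ and $\alpha_1[C]=\alpha[C+\F v]$. By induction $\alpha_0=\alpha_1=0$, so $\alpha$ vanishes on $D_{v^\perp}$. Applying Lemma \ref{lem_norm} to $a=\fd{v,x}$ and $\beta(c)=\alpha(x+v\otimes c)$, we find that $\alpha$ takes the same value on linked elements. By Theorem \ref{thm_chain} every value of $\alpha$ is killed by an extension of odd degree, so it is zero.
\end{proof}

We write $U(X)=U(E_X)$, and we let $P(X)$ be its quotient by the symbols of the codes which contain a pair. For $X=\{1,\dots,n\}$ we write $P_n=\bigoplus_rP_{n,r}$.

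\begin{coro}\label{cor_descent}
An invariant $\alpha\in IC(D_n)$ belongs to $IC(F_n)$ if and only if $\alpha[C]=0$ for all codes $C$ containing a pair. In particular $IC(F_n)$ embeds in $\Hom(P_n,h^*(K))$.
\end{coro}

\begin{proof}
By Theorem \ref{thm_detect}, the condition means that $\alpha_1=0$ in \eqref{eq_alpha01} for every pair $v$. It is necessary because $\fd{c,c}$ is hyperbolic for all $c$. If it holds, Lemma \ref{lem_norm} shows that $\alpha(x+v\otimes c)=\alpha(x)$ whenever $v$ is a pair and both sides are defined. By Witt's chain equivalence theorem \cite[I.5.2]{Lam}, any two diagonalizations of a form are joined by such steps.
\end{proof}

\section{The combinatorics of codes}\label{sec_codes}

\subsection{Products and contractions}

The direct sum of codes defines a product $U(X)\otimes U(X')\to U(X\sqcup X')$, which passes to the quotients $P$. For a pair $v\subset X$ and a code $C$ on $X$, let $\bar C$ be the projection of $C\cap v^\perp$ to $E_{X\setminus v}$. We define the \emph{contraction} along $v$ by
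\[ \ct_v[C]=\begin{cases}[\bar C]&\text{if } C\not\subset v^\perp,\\ 0&\text{if } C\subset v^\perp.\end{cases} \]

\begin{lem}
This defines a linear map $U(X)\to U(X\setminus v)$, and contractions along disjoint pairs commute. If $s_v$ is the transposition of the two points of $v$, then
\begin{equation}\label{eq_skein}
 [C]+[s_vC]=[v]\cdot\ct_v[C].
\end{equation}
In particular the permutations of $X$ act trivially on $P(X)$.
\end{lem}

\begin{proof}
Let $C_0$ be the span of independent vectors $c_1,\dots,c_{r-1}$ as in \eqref{eq_add}. If $C_0\subset v^\perp$, then $\ct_v[C_0,z]=\fd{z,v}[\bar C_0]$. If not, we may change $z$ modulo $C_0$ so that $z\in v^\perp$. The projection is injective on $C_0^\perp\cap v^\perp$, and so $\ct_v[C_0,z]=[\bar C_0,\bar z]$. In both cases the result is additive in $z$.

Contracting along several disjoint pairs gives $0$ unless they define independent linear forms on $C$, and in that case it gives the projection of their common kernel. This does not depend on the order.

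Both sides of \eqref{eq_skein} vanish if $C\subset v^\perp$. Otherwise write $C=C_0+\F z$ with $C_0=C\cap v^\perp$. Then \eqref{eq_skein} reads $[C_0,z]+[C_0,z+v]=[C_0,v]$.
\end{proof}

\subsection{Diagrams}

Let $0_n$ be the zero code of length $n$, and let $\cH=\{(c,c+|c|\one) : c\in\F^4\}$ be the extended Hamming code of length $8$, where $\one$ denotes the all-one vector. We recall from \cite{Ple} that a code of length $6$ and dimension $3$ is spanned by pairs, and that a code of length $10$ and dimension $5$ is either spanned by pairs or the direct sum of a copy of $\cH$ and a pair.

\begin{defi}
A diagram of size $s$ on $X$ consists of a finite set $Y_0$ carrying the zero code, of sets $Y_1,\dots,Y_s$ each carrying a copy of $\cH$, and of a partition of $X\sqcup Y$ into pairs, where $Y=\bigsqcup Y_i$. Its value in $U(X)$ is obtained from the product of these $s+1$ codes by contracting along the pairs inside $Y$, renaming each remaining point of $Y$ as its partner in $X$, and multiplying by $[v]$ for each pair $v$ of the partition inside $X$.
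\end{defi}

The value has degree $r$, where $|Y_0|=|X|-2r$. Note that $\ct_{\{y,y'\}}([C]\cdot[\{y',z\}])$ is $[C]$ with $y$ renamed as $z$. So the value can also be computed by multiplying by the code spanned by the partition, placed on $X\sqcup Y'$ for a copy $Y'$ of $Y$, and contracting each point of $Y$ with its copy. On four points, relation \eqref{eq_add} with $c_1=\{1,2,3,4\}$ gives
\begin{equation}\label{eq_exchange}
 [\{1,2\}][\{3,4\}]+[\{1,3\}][\{2,4\}]+[\{1,4\}][\{2,3\}]=0 .
\end{equation}
Hence three diagrams which differ only by the way in which four given points are paired have values with sum zero.

\begin{lem}
The values of the diagrams span $U(X)$.
\end{lem}

\begin{proof}
These spans, for varying $X$, are stable under products and contractions. Let $w\subset X$ have four elements, and let $s_w$ be the involution $c\mapsto c+\fd{c,w}w$. Contracting the points of $w$ with the first four points of $\cH$ in $[C][\cH]$ gives $[s_wC]$. So $[C]$ is in the span if and only if $[s_wC]$ is.

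If $C$ has an element $c$ with $4\le|c|<|X|$, choose $w$ with $|w\cap c|=3$, so that $|s_wc|=|c|-2$. Repeating this, we may assume that $C$ contains a pair, or that $C\subset\{0,X\}$. In the first case $[C]=[v][C']$ and we use induction on $|X|$. The symbol $[X]$ is a sum of symbols of pairs by \eqref{eq_add}, and the zero code is the value of a diagram.
\end{proof}

Fix $n$ and $r$. We filter $P_{n,r}$ by the size of diagrams, and we write $\mathrm{gr}_s$ for the quotient of the span of the diagrams of size at most $s$ by the span of those of size less than $s$.

\begin{lem}\label{lem_gr}
The class in $\mathrm{gr}_s$ of a diagram of size $s$ depends only on the number of pairs joining $Y_i$ and $Y_j$, for all $i,j$. It is zero if some pair lies inside $X$ or inside one $Y_i$, if three pairs join $Y_i$ and $Y_j$ with $i,j\ge1$, or if two pairs join $Y_0$ and some $Y_i$.
\end{lem}

\begin{proof}
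A pair inside $X$ or $Y_0$ gives zero by definition. A contraction of $\cH$ has length $6$ and dimension $3$, so it is spanned by pairs. Thus a pair inside $Y_i$ lowers the size. By \eqref{eq_skein}, permuting the points of $Y_i$ then changes the value by diagrams of smaller size, which proves the first claim.

Contracting $[\cH][\cH]$ along three pairs gives length $10$ and dimension $5$, so again the size drops. Contracting two points of $\cH$ with points of $Y_0$ leaves a code $[v_1+v_2,v_2+v_3]$, where the $v_i$ are disjoint pairs. This equals $[v_1,v_2]+[v_1,v_3]+[v_2,v_3]$, a sum of diagrams of size $0$.
\end{proof}

We therefore write such a class as a monomial in symbols $(ij)$, $0\le i,j\le s$, with one factor for each pair joining $Y_i$ and $Y_j$. The monomial has degree $4s-r$, and is \emph{admissible} in the sense that $i$ occurs at most $|Y_i|$ times. The class is invariant under permutations of $1,\dots,s$. When one of the four points is in $X$, relation \eqref{eq_exchange} says that we may substitute
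\begin{equation}\label{eq_triangle}
 (ij)=(il)+(lj)
\end{equation}
in any monomial, provided that the three resulting monomials are admissible.

\subsection{Reduction to paths}

Let $\mathcal T_r$ be the set of triples of integers $(a,b,c)$ with $a,b\ge0$, $c\in\{0,1\}$ and $3a+4b+5c=r$.

\begin{prop}\label{prop_bound}
Let $n>2r$. Then $\dim P_{n,r}\le|\mathcal T_r|$, and the map $P_{2r+1,r}\to P_{n,r}$ given by $C\mapsto C\oplus0_{n-2r-1}$ is onto. Moreover $P_{13,5}=0$.
\end{prop}

\begin{proof}
For a monomial in $\mathrm{gr}_s$, let $j_i$ be the number of its factors $(ai)$ with $a<i$. We first show that $\mathrm{gr}_s$ is spanned by the \emph{paths} $\prod_i(i-1,i)^{j_i}$, by descending induction on $(j_1,\dots,j_s)$ in the lexicographic order.

Take a nonzero monomial which is not a path, and let $i$ be minimal such that it has a factor $(ai)$ with $a<b=i-1$. By Lemma \ref{lem_gr}, at most two pairs join $Y_b$ to $Y_{b-1}$, and at most two join it to $Y_i$. So some point of $Y_b$ is paired with a point $w$ of $X$ or of some $Y_l$ with $l>i$. Relation \eqref{eq_exchange} reads
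\[ (ai)(bw)=(bi)(aw)+(ab)(iw). \]
The last term is lexicographically larger. The first term has the same sequence $(j_1,\dots,j_s)$, the same factors among the indices less than $i$, and one more factor $(bi)$. Repeating this step we arrive at a path.

We write a path as the word $j_1j_2\cdots j_s$. By Lemma \ref{lem_gr} we may assume that $j_1\le1$ and that all letters are at most $2$. Put $e=(i-1,i)$, $f=(i,i+1)$ and $g=(i+1,i+2)$. For $i\ge2$ we have $e^3=f^3=(e+f)^3=0$, by Lemma \ref{lem_gr} and \eqref{eq_triangle}. Hence $e^2f=ef^2$ and $e^2f^2=0$. In terms of subwords not involving the first letter,
\begin{equation}\label{eq_rule1}
 21=12,\qquad 22=0 .
\end{equation}
For $i\ge1$, exchanging the indices $i$ and $i+1$ replaces $e,f,g$ by $e+f$, $f$, $f+g$. We apply this to words in which the powers of $e,f,g$ are $e$, $ef$, $eg$ and $eg^2$, and get successively
\begin{equation}\label{eq_rule2}
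 010=0,\qquad 020=0,\qquad 011=110,\qquad 012=120 .
\end{equation}
The first two rules also hold at the end of a word, without the final letter. All monomials used here are admissible: a positive index occurs at most six times, and the index $0$ at most once, while $Y_0\neq\emptyset$.

Consider a maximal block of nonzero letters preceded by a letter $0$. If it has length one, or begins with $22$, the word vanishes. Otherwise the rules move its first two letters to the left. So we may assume that all letters $0$ are at the end. By \eqref{eq_rule1} we are left with the words $1^a0^b$ and $1^{a+1}2\,0^b$, for which $r=3a+4b$ and $r=3a+4b+5$ respectively. Summing over $s$ gives the bound. In these diagrams all the points of $Y_0$, except at most one, are paired with points of $X$, which gives the surjectivity.

Finally, for $(n,r)=(13,5)$ the only remaining monomial is $(01)(12)^2$, and $|Y_0|=3$. By \eqref{eq_triangle} it equals $(01)^3+(01)(02)^2=0$.
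\end{proof}

\subsection{Some explicit codes}

Let $\cS$ be the simplex code of length $7$ and dimension $3$, whose nonzero elements all have cardinality $4$. If $C$ is a code on a set $X$ of odd cardinality, let $\cS\star C$ be the code on $\{1,\dots,6\}\sqcup X$ spanned by $C$ and by the elements of $\cS$, in which the point $7$ is replaced by the whole set $X$. The operation $C\mapsto\cS\star C$ respects \eqref{eq_add} and the presence of a pair, so it acts on the spaces $P$.

Let $\cR_0=0_1$. Let $\cR_1$ be the code of dimension $5$ on the eleven points $*,1,1',\dots,5,5'$ spanned by the $v_i+v_j$, where $v_i=\{i,i'\}$, and by $\{*,1,2,3,4,5\}$. For $(a,b,c)\in\mathcal T_r$ we put
\[ \cT_{a,b,c}=\underbrace{\cS\star\cdots\star\cS\,\star}_{a}\,(\cH^{\oplus b}\oplus\cR_c). \]
This code has length $2r+1$ and dimension $r$. Let $\eta:P_n\to P_{n+2}$ be given by $C\mapsto C\oplus0_2$.

\begin{lem}\label{lem_eta}
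If $b+c>0$, then $\eta[\cT_{a,b,c}]=0$.
\end{lem}

\begin{proof}
If a pair $v$ is orthogonal to $c_1,\dots,c_r$, then by \eqref{eq_add} we may add $v$ to any $c_i$ without changing $[c_1,\dots,c_r]$ in $P(X)$. It follows that $\eta$ commutes with $C\mapsto\cS\star C$. As $[\cR_1\oplus0_2]$ lies in $P_{13,5}=0$, it remains to show that $[\cH\oplus0_3]=0$ in $P_{11}$.

On the eleven points above, take
\[ c_1=v_1+v_2,\quad c_2=v_3+v_4,\quad c_3=v_1+v_3+v_5,\quad z=\{*,1,2,5\},\quad z'=\{*,3,4,5\}. \]
In $[c_1,c_2,c_3,z]$ we may remove $v_3$ and $v_4$ from $c_2$, so this symbol vanishes. So does $[c_1,c_2,c_3,z']$, by symmetry, and hence $[c_1,c_2,c_3,z+z']=0$. In the last symbol we may remove $v_5$ from $c_3$, and the resulting code is $\cH\oplus0_3$.
\end{proof}

\section{Construction of invariants}\label{sec_constr}

In this section $n=2m+1$, so that $E_n$ is nondegenerate of dimension $2m$.

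\subsection{Divided powers of the Arason invariant}

Garrel constructs in \cite[\S2]{G2} invariants $\gamma_d:I^3\to h^{3d}$, denoted there by $u^{(3)}_{3d}$. They satisfy $\gamma_0=1$, $\gamma_1=e_3$ and $\gamma_d(q+q')=\sum_i\gamma_i(q)\gamma_{d-i}(q')$, and for $d\ge2$ they vanish on $3$-fold Pfister forms. The same vanishing holds for scalar multiples of such forms, since $\fd{\lambda}\pfis{a,b,c}=\pfis{a,b,\lambda}+\pfis{a,b,\lambda c}$ in the Witt ring. We view $\gamma_d$ as an invariant of $F_n$ through $q\mapsto q\perp\fd1$.

\begin{lem}\label{lem_gamma}
For $3a\le m$, the coefficient $\gamma_d[\cT_{a,0,0}\oplus0_{2m-6a}]$ is $1$ if $d=a$, and $0$ otherwise.
\end{lem}

\begin{proof}
Let $q_C$ be the Witt class of $q_x\perp\fd1$, where $x=\sum c_i\otimes t_i$ for a basis $(c_i)$ of $C$. Then $q_{\cS\star C}=\pfis{t,t',t''}+\fd{\lambda}q_C$, where $t,t',t''$ are the three new variables and $\lambda$ is a monomial in them. So for the code in the statement, $\gamma_d$ is the $d$-th elementary symmetric function of $a$ symbols of degree $3$ in disjoint variables.
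\end{proof}

\subsection{Pfister forms attached to a diagonalization}

For $x\in D_n(L)$, the even Clifford algebra of $q_x$ has the usual basis $(z_v)_{v\in E_n}$. We have $z_vz_w=(-1)^{\fd{v,w}}z_wz_v$, and the square class of $z_v^2$ is $\fd{v,x}$. This algebra is split, since its class is $\omega(x)$.

Let $\kappa$ be a hyperbolic quadratic form on $E_n$ with polar form $\fd{\ ,\ }$. Then $\sigma_\kappa(z_v)=(-1)^{\kappa(v)}z_v$ defines an involution. A decomposition of $\kappa$ into hyperbolic planes expresses it as a tensor product of $m$ orthogonal involutions on quaternion algebras. Becher's theorem \cite{Bec} states that a split tensor product of quaternion algebras with involution, if it is of orthogonal type, is adjoint to a Pfister form. That form is unique, because similar Pfister forms are isometric.

\begin{defi}
We write $\pi_\kappa(x)\in h^m(L)$ for the class of the $m$-fold Pfister form to which $\sigma_\kappa$ is adjoint. This defines $\pi_\kappa\in IC(D_n)$.
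\end{defi}

\begin{lem}\label{lem_pi}
We have $\pi_\kappa[C]=1$ if $\dim C=m$ and $\kappa$ vanishes on $C$, and $\pi_\kappa[C]=0$ otherwise.
\end{lem}

\begin{proof}
Every code lies in one of dimension $m$, so it suffices to evaluate $\pi_\kappa$ at $x=\sum c_i\otimes t_i$, where $c_1,\dots,c_m$ is a basis of a code $C$. If $\kappa(v)=1$ for some $v\in C$, then a scalar multiple of $z_v$ is skew-symmetric with square $1$. So $\sigma_\kappa$ is hyperbolic and $\pi_\kappa(x)=0$. Otherwise, complete the $c_i$ to a symplectic basis $(c_i,f_i)$ with $\kappa(f_i)=0$. The $i$-th quaternion factor is split and its involution has discriminant $\fd{c_i+f_i,x}=t_i$. Hence $\pi_\kappa(x)=(t_1)\cdots(t_m)$.
\end{proof}

For $\eps\in\{\pm1\}^n$, put $\kappa_\eps(c)=\frac12\sum_{i\in c}\eps_i \bmod 2$. Every quadratic form on $E_n$ with polar form $\fd{\ ,\ }$ is equal to $\kappa_\eps$ for exactly two opposite vectors $\eps$. Since
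\[ \sum_{c\in E_n}(-1)^{\kappa_\eps(c)}=\mathrm{Re}\prod_{i}(1+\eps_i\sqrt{-1}) \]
in $\mathbb C$, the form $\kappa_\eps$ is hyperbolic if and only if $\sum\eps_i\equiv\pm1\bmod 8$. So the hyperbolic forms correspond bijectively to the \emph{normalized} vectors, by which we mean those with $\sum\eps_i=8j(\eps)+1$ for an integer $j(\eps)$.

We have $-\lfloor\frac{m+1}4\rfloor\le j(\eps)\le\lfloor\frac m4\rfloor$. The Laurent polynomials over $\F$ with exponents in this range have the basis
\[ \beta_d=(1+y)^d\,y^{-\lceil d/2\rceil},\qquad 0\le d\le\ell(m). \]

\begin{defi}
We define invariants $b_0,\dots,b_{\ell(m)}$ of degree $m$ by
\[ \sum_{\eps\ \mathrm{normalized}}\pi_{\kappa_\eps}\,y^{j(\eps)}=\sum_d b_d\,\beta_d . \]
\end{defi}

By Lemma \ref{lem_pi}, $b_d[C]=0$ if $\dim C<m$. If $\dim C=m$, then $\sum_d b_d[C]\beta_d$ is the polynomial
\[ \Sh(C)=\sum y^{j(\eps)}\in\F[y,y^{-1}], \]
where the sum runs over the $2^m$ normalized $\eps$ such that $\kappa_\eps$ vanishes on $C$. This is a mod $2$ version of the shadow enumerator of Conway and Sloane \cite{CoS}.

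\begin{prop}
The $b_d$ are invariants of $F_n$.
\end{prop}

\begin{proof}
Suppose that $C$ contains a pair $v$ and that $\kappa_\eps$ vanishes on $C$. The two signs of $\eps$ on $v$ are then opposite. Exchanging them preserves $j(\eps)$, and adds to $\kappa_\eps$ the linear form $\fd{v,\cdot}$, which vanishes on $C$. So the terms of $\Sh(C)$ cancel in pairs, and Corollary \ref{cor_descent} applies.
\end{proof}

\subsection{Independence}

\begin{lem}\label{lem_order}
The polynomial $\Sh(\cT_{a,b,c})$ vanishes at $y=1$ to order exactly $a+2b+2c$.
\end{lem}

\begin{proof}
We have $\Sh(\cR_0)=1$. If $\kappa_\eps$ vanishes on $\cR_1$, the two signs are either opposite on each $v_i$ or equal on each $v_i$, and $\eps_*+\sigma\equiv0\bmod4$ where $\sigma=\eps_1+\dots+\eps_5$. The first case gives $16$ normalized vectors, all with $j=0$. In the second case the normalized vectors have $\eps_*=-1$ and $\sigma=5$, $1$ or $-3$. So $\Sh(\cR_1)=16+y+10+5y^{-1}=y+y^{-1}$.

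The form $\kappa_\eps$ vanishes on $\cH$ exactly when the set of negative signs belongs to $\cH$. This gives $\Sh(\cH\oplus C)=(y+14+y^{-1})\Sh(C)$.

Likewise $\kappa_\eps$ vanishes on $\cS$ when the set of negative signs is in the Hamming code of length $7$. The normalized solutions are the seven sets of cardinality $3$, with $j=0$, and the full set, with $j=-1$. Four of the former avoid the point $7$. From solutions $\eps$ for $\cS$ and $\eps'$ for $C$ we get the solution $(\eps_1,\dots,\eps_6,\eps_7\eps')$ for $\cS\star C$, with $j=j(\eps)+\eps_7\,j(\eps')$. By counting, these are all the solutions. Therefore
\[ \Sh(\cS\star C)(y)=4\Sh(C)(y)+(3+y^{-1})\Sh(C)(y^{-1})=(1+y^{-1})\Sh(C)(y^{-1}).\qedhere \]
\end{proof}

\begin{prop}\label{prop_P}
The symbols $[\cT_{a,b,c}]$ for $(a,b,c)\in\mathcal T_m$ are a basis of $P_{2m+1,m}$, and $\Sh$ maps this space isomorphically onto the span of the $\beta_d$ with $m/3\le d\le\ell(m)$. For $r<m$, the space $P_{2m+1,r}$ is zero unless $r=3d$, in which case it has the basis $\eta^{m-r}[\cT_{d,0,0}]$.
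\end{prop}

\begin{proof}
For $(a,b,c)\in\mathcal T_m$ and $d=a+2b+2c$, we have $2b+c=3d-m$ and $a=m-2d-c$. So $d$ determines the triple. The values which occur are those with $3d\ge m$ such that either $2d<m$, or $2d=m$ and $d$ is even. These are exactly the integers with $m/3\le d\le\ell(m)$.

By Lemma \ref{lem_order}, $\Sh(\cT_{a,b,c})$ is the sum of $\beta_d$ and of some $\beta_{d'}$ with $d'>d$. Together with the bound of Proposition \ref{prop_bound}, this proves the first statement. The second follows from the first one applied to $r$, the surjectivity in Proposition \ref{prop_bound}, and Lemmas \ref{lem_eta} and \ref{lem_gamma}.
\end{proof}

\section{The classification}\label{sec_class}

\subsection{Forms of odd dimension}

For $0\le d\le\ell(m)$ we define $\varphi_d\in IC(F_{2m+1})$ and $p_d\in P_{2m+1}$, both of degree $\min(3d,m)$, as follows. If $3d<m$, then $\varphi_d=\gamma_d$ and $p_d=\eta^{m-3d}[\cT_{d,0,0}]$. If $3d\ge m$, then $\varphi_d=b_d$ and $p_d$ is determined by $\Sh(p_d)=\beta_d$. Note that $\lfloor m/3\rfloor\le\ell(m)$ for all $m$.

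\begin{thm}\label{thm_odd}
The $h^*(K)$-module $IC(F_{2m+1})$ is free with basis $\varphi_0,\dots,\varphi_{\ell(m)}$.
\end{thm}

\begin{proof}
By Proposition \ref{prop_P}, the $p_d$ are a basis of $P_{2m+1}$. The coefficients of the $\varphi_d$ form the dual basis. For the $b_d$ this holds by definition. For the $\gamma_d$ it follows from Lemma \ref{lem_gamma}, and from the fact that an invariant of degree less than $m$ has no nonzero coefficient in degree $m$. We conclude with Corollary \ref{cor_descent}.
\end{proof}

\subsection{Forms of even dimension}

Let $n=2m+2\ge4$. We have $E_n=E_{n-1}\oplus\F\one$, which amounts to writing a diagonal form as $\fd{\lambda}(q_x\perp\fd1)$ with $x\in D_{n-1}(L)$. So an invariant of $D_n$ can be written uniquely as
\[ \alpha=\alpha_0(x)+(\lambda)\,\alpha_1(x),\qquad \alpha_0,\alpha_1\in IC(D_{n-1}). \]
Let $J$ be the set of integers $0\le d\le\ell(m)$ such that $d$ is odd or $3d\le m+1$.

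\begin{thm}\label{thm_even}
The $h^*(K)$-module $IC(F_{2m+2})$ is free, with a basis consisting of:
\begin{enumerate}[label=(\roman*)]
\item the $\varphi_d$ for $d\in J$;
\item the $(\lambda)\varphi_d$ for $d\in J$ with $3d\ge m$;
\item the invariant $\varphi_{d+1}+(\lambda)\varphi_d$, if $m=3d+1$ with $d$ odd.
\end{enumerate}
The invariants in (i) are a basis of the even invariants, that is, of the invariants of similarity classes.
\end{thm}

\begin{proof}
For a code $C$ of odd length, put $C^0=C\oplus0_1$ and $C^+=C^0+\F\one$. By \eqref{eq_add}, the symbols $[C^0]$ and $[C^+]$ span $U$ in even length. In length $n$ we have $\alpha[C^0]=\alpha_0[C]$ and $\alpha[C^+]=\alpha_1[C]$.

If $\alpha\in IC(F_n)$, then $\alpha_0,\alpha_1\in IC(F_{n-1})$. Assume conversely that the latter holds. Then $\alpha$ is symmetric in the first $n-1$ coordinates, and it satisfies the condition of Corollary \ref{cor_descent} for the pairs which avoid the last point. So it only remains to consider $v=\{n-1,n\}$. The condition is that $\alpha$ vanishes on $[C^+][v]$ and $[C^0][v]$, for all codes $C$ of length $2m-1$. Since $v=\{1,\dots,2m\}+\one$, this reads
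\begin{equation}\label{eq_even}
 \alpha_1\circ\iota=0,\qquad \alpha_0\circ\iota=\alpha_1\circ\eta,
\end{equation}
where $\iota:P_{2m-1}\to P_{2m+1}$ is given by $C\mapsto(C^+)^0$.

Let $(p'_d)$ be the basis of $P_{2m-1}$ defined above. By Lemma \ref{lem_eta} and the triangularity in the proof of Proposition \ref{prop_P}, we have $\eta p'_d=p_d$ if $3d\le m-1$, and $\eta p'_d=0$ otherwise.

If $3d<m-1$, then $\iota p'_d$ lies in $P_{2m+1,3d+1}=0$. If $C$ has dimension $m-1$, the vectors which contribute to $\Sh(\iota C)$ are the $(\eps,-1,1)$ and $(-\eps,1,1)$, where $\eps$ contributes to $\Sh(C)$. So $\Sh(\iota C)(y)=\Sh(C)(y)+\Sh(C)(y^{-1})$. Now $\beta_d(y)+\beta_d(y^{-1})$ is $\beta_{d+1}$ for odd $d$, and $0$ for even $d$. Hence $\iota p'_d=p_{d+1}$ if $d$ is odd and $3d\ge m-1$, and $\iota p'_d=0$ otherwise. For odd $d$, the inequalities $d\le\ell(m-1)$ and $d+1\le\ell(m)$ are equivalent. So the indices $d+1$ obtained in this way are exactly those not in $J$.

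Write $\alpha_0=\sum\mu_d\varphi_d$ and $\alpha_1=\sum\nu_d\varphi_d$. The first equation in \eqref{eq_even} says that $\nu_d=0$ for $d\notin J$. The second says that $\mu_d=0$ for $d\notin J$ and $\nu_d=0$ for $3d<m$, with one exception: if $m=3d+1$ with $d$ odd, the conditions $\mu_{d+1}=\nu_d=0$ are replaced by $\mu_{d+1}=\nu_d$. This gives the basis. Finally, $\alpha$ is even exactly when $\alpha_1=0$.
\end{proof}

\subsection{Spin groups}

We realize $\Spin_n$ as the spin group of $\fd{1,\dots,1}$. The group $G(L)=H^1(L,\mu_2)$ acts on $H^1(L,\Spin_n)$, with quotient $F_n(L)$; we write $q_\xi$ for the form attached to a torsor $\xi$. By \cite[\S2.2]{G1}, every $\alpha\in IC(\Spin_n)$ determines an invariant $\widetilde\alpha\in IC(F_n)$ such that
\[ \alpha(t\cdot\xi)=\alpha(\xi)+(t)\,\widetilde\alpha(q_\xi), \]
and $\widetilde\alpha=0$ if and only if $\alpha\in IC(F_n)$.

Let $\kappa_0(c)=|c|/2 \bmod 2$. If $2m+1\equiv\pm1\bmod 8$, this form is hyperbolic on $E_{2m+1}$. Its normalized sign vector is constant, and is the only one for which $j$ takes the extreme value that occurs in $\beta_{\ell(m)}$ alone. Therefore $\pi_{\kappa_0}=\varphi_{\ell(m)}$, and we denote this invariant by $\pi$. If $8$ divides $n$, then $\ell(m)$ is odd, so $\pi$ and $(\lambda)\pi$ belong to the basis of Theorem \ref{thm_even}.

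For $n\equiv\pm1 \bmod 8$ the spin representation is orthogonal, and for $n\equiv0\bmod 8$ so is a half-spin representation. Twisting it by $\xi$ gives a quadratic form $\Delta_\xi$, with $\Delta_{t\cdot\xi}\simeq\fd t\Delta_\xi$. Its adjoint involution is the canonical involution of the even Clifford algebra of $q_\xi$, or of one of its two factors \cite[\S8]{BOI}. This is the involution $\sigma_{\kappa_0}$, so $\Delta_\xi$ is similar to the Pfister form with class $\pi(q_\xi)$. It follows that
\[ \psi(\xi)=(\delta)\,\pi(q_\xi),\qquad\text{for any nonzero value $\delta$ of }\Delta_\xi, \]
is a well-defined invariant of degree $m+1$, with $\widetilde\psi=\pi$. If $8$ divides $n$, then $\psi'=(\delta)(\lambda)\pi$ is well defined too, of degree $m+2$, and $\widetilde{\psi'}=(\lambda)\pi$.

\begin{thm}\label{thm_spin}
Let $n\ge3$. The $h^*(K)$-module $IC(\Spin_n)$ is free. A basis is given by the basis of $IC(F_n)$ in Theorem \ref{thm_odd} or \ref{thm_even}, together with $\psi$ if $n\equiv\pm1\bmod8$, and with $\psi$ and $\psi'$ if $n\equiv0\bmod8$.
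\end{thm}

\begin{proof}
We have to show that $\widetilde\alpha$ is always a combination of $\widetilde\psi$ and $\widetilde{\psi'}$, where the undefined terms are omitted.

Let $C$ be a code of dimension $r$ on which $\kappa_0$ is not zero. Its preimage in $\Spin_n$ is isomorphic to $\mu_4\times\mu_2^{r-1}$, with $-1\in\mu_4$. Over $L=K(t,t_2,\dots,t_r)((t_1))$, let $\xi$ be induced by the torsor $(t_1,\dots,t_r)$ under this subgroup. The automorphism $t_1\mapsto t^2t_1$ of $L$ sends $\xi$ to $t\cdot\xi$, and acts trivially on $h^*(L)$. So $(t)\,\widetilde\alpha(q_\xi)=0$. As $q_\xi$ does not involve $t$, we get $\widetilde\alpha(q_\xi)=0$, and $\widetilde\alpha[C']=0$ for all $C'\subset C$.

Consequently, if $\widetilde\alpha[C]\ne0$, then $\kappa_0$ vanishes on the orthogonal of $C$ in $E_n$, which is thus totally isotropic. For odd $n$ this means that $\dim C=m$ and that $\kappa_0$ vanishes on $C$, which forces $n\equiv\pm1\bmod8$. Any two such codes are joined by a sequence of such codes in which consecutive terms meet in dimension $m-1$. On the third code of dimension $m$ through such an intersection, $\kappa_0$ is not zero. So by \eqref{eq_add}, all these codes have the same coefficient. By Lemma \ref{lem_pi} and Theorem \ref{thm_detect}, $\widetilde\alpha$ is a multiple of $\pi$.

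For even $n$, write $\widetilde\alpha=\alpha_0+(\lambda)\alpha_1$. The orthogonal of any code contains $\one$. So if $\widetilde\alpha[C^0]$ or $\widetilde\alpha[C^+]$ is nonzero, then $4$ divides $n$ and $\kappa_0$ vanishes on the orthogonal of $C$ in $E_{n-1}$. The previous argument now applies to $\alpha_0$ and $\alpha_1$: they vanish unless $8$ divides $n$, and in that case they are multiples of $\pi$.
\end{proof}

\end{document}
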